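\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb R}
\def\U{\mathcal U}
\def\X{\mathcal X}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[Failure of the $C^r$ stability conjecture]{Failure of the $C^r$
stability conjecture for geodesic flows, $2<r<3$, and applications to
persistence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $r\in(2,3)$ and every closed oriented surface of genus at least
two, we construct a $C^r$ Riemannian metric whose geodesic flow is $C^r$
structurally stable but not Anosov. No nearby metric has conjugate points
or a non-hyperbolic closed geodesic.
\end{abstract}

\maketitle

\section{Introduction}

The stability conjecture of Palis and Smale \cite{PS} predicts that a
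dynamical system whose orbit structure survives all $C^r$ small
perturbations must be hyperbolic. Ma\~n\'e \cite{Mane} proved it for $C^1$
diffeomorphisms. His argument depends on Franks' lemma \cite{Franks}, which
realizes a small change of the derivative along a piece of orbit by a $C^1$
small change of the system that leaves this orbit in place.

For geodesic flows it is the metric that one perturbs, and the $C^2$
topology on metrics plays the role of the $C^1$ topology on flows. Franks'
lemma is due here to Contreras and Paternain \cite{CP} on surfaces, to
Contreras \cite{Con} in higher dimension, and to Lazrag, Rifford and
Ruggiero \cite{LRR} for conformal, or Ma\~n\'e, perturbations.

A series of theorems now says that, for smooth metrics, persistence in the
$C^2$ topology forces hyperbolicity. Ruggiero \cite{Rug} showed that the
$C^2$ interior of the set of metrics without conjugate points consists of
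Anosov metrics. It is proved in \cite{LRR} that $C^2$ persistently
hyperbolic periodic orbits have a hyperbolic closure, and that a $C^2$
persistently expansive geodesic flow on a surface is Anosov. The $C^2$
stability conjecture was established for several classes of manifolds
without conjugate points in \cite{RR,PR}, and for all surfaces by Contreras
and Mazzucchelli \cite{CM}. Knieper and Schulz \cite{KS} deduced that a
surface with $C^2$ persistently hyperbolic closed geodesics has an Anosov
geodesic flow.

One may ask whether these results express a property of persistence itself,
or only the flexibility of the $C^2$ topology. We show that their analogues
fail in every H\"older class between $C^2$ and $C^3$.

For $r=2+\alpha$ with $0<\alpha<1$, let $\mathcal G^r(M)$ be the space of
metrics on $M$ whose second derivatives are $\alpha$-H\"older, with its
usual topology. A property of $g$ is \emph{$C^r$ persistent} if it holds on
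a neighborhood of $g$ in $\mathcal G^r(M)$. This is stronger than
persistence from Ma\~n\'e's viewpoint, which allows only conformal
perturbations.

\begin{theorem}\label{main}
Let $M$ be a closed oriented surface of genus at least two and let $2<r<3$.
Every smooth conformal class on $M$ contains a nonpositively curved metric
$g\in\mathcal G^r(M)$ with the following properties:
\begin{enumerate}
\item the curvature of $g$ vanishes on a minimal geodesic lamination, so
that the geodesic flow of $g$ is not Anosov;
\item $g$ has a neighborhood in $\mathcal G^r(M)$ in which no metric has
conjugate points.
\end{enumerate}
\end{theorem}

The estimate behind Theorem \ref{main} has two applications to persistence.
Both concern the same metric $g$.

\begin{theorem}\label{hyp}
The closed geodesics of $g$ are $C^r$ persistently hyperbolic, but the
closure of the set of periodic orbits is not a hyperbolic set.
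\end{theorem}

\begin{theorem}\label{stab}
The geodesic flow of $g$ is $C^r$ persistently expansive. It is $C^r$
structurally stable: the geodesic flow of every $g'\in\mathcal G^r(M)$ near
$g$ is orbit equivalent to it, by a homeomorphism that tends to the identity
as $g'\to g$. Thus the $C^r$ stability conjecture for geodesic flows is
false for every $r\in(2,3)$.
\end{theorem}

The metric $g$ is of class $C^r$ and no smoother. These theorems therefore
do not decide the conjecture for smooth metrics, nor for $r\ge3$.

The curvature of $g$ is comparable to $-\delta^\alpha$, where $\delta$ is
the distance to the lamination. To create conjugate points, one would like
to add a small curvature $\tau>0$ along the leaves without moving them, as
in Franks' lemma. The following heuristic explains why this cannot be done.
Two leaves at distance $s$ travel together for a time $s^{-\alpha/2}$.
Suppose that $s^\alpha=L\tau$, where $L$ is a large constant. A $C^r$ small
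perturbation then adds almost the same curvature between the leaves as on
them, and so changes their distance by about $\tau s^{1-\alpha}$. This
pushes geodesics off the lamination, into curvature about
$-(\tau s^{1-\alpha})^\alpha=-L^{1-\alpha}\tau$, which outweighs the
curvature added. The main difficulty in the proof is that a displaced
geodesic might land on another leaf and gain nothing.

The polynomially decaying gaps of our lamination are modelled on Denjoy's
counterexamples, which Herman \cite{Herman} realized in $C^{3-\varepsilon}$
twist maps. A non-closed flat geodesic on a nonpositively curved surface of
finite regularity, asymptotic to a closed one, was recently constructed by
Qiu \cite{Qiu}. Neither work concerns stability.

In Section \ref{prelim} we build the metric, describe the geometry near the
lamination and prove the key estimate, Proposition \ref{key}. Theorem
\ref{main} is proved in Section \ref{pfmain}, and Theorems \ref{hyp} and
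\ref{stab} in Section \ref{pfapp}. Two technical lemmas are proved in the
appendices.

\section{Preliminaries on laminations and Jacobi fields}\label{prelim}

Set $\alpha=r-2$ and $\beta=(1+\alpha)/2$. Let $h$ be the hyperbolic metric
of the given conformal class. Let $\lambda_h$ be the stable geodesic
lamination of a pseudo-Anosov map with orientable foliations \cite{FLP}. It
is minimal and oriented, it has no closed leaf, and its complement is a
finite union of ideal polygons.

The construction depends on a large parameter $\Lambda$. The letters $c,C$
denote positive constants, which may change from line to line and depend
only on $M,h,\lambda_h,\alpha$. The constants $c_*,C_*$ may also depend on
$\Lambda$. The symbols $\asymp$ and $\asymp_*$ are used accordingly.
Distances between geodesics are measured in the universal cover.

\subsection{The metric}

Put $\Theta=\Lambda^{\beta/(\beta-\alpha)}$. Define $\omega$ by
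$\omega(0)=0$, $\omega=1$ on $[1,\infty)$, and
\[
\omega(x)=\max(x^\beta,\Theta^{-\alpha})\quad(\Theta^{-1}\le x\le1),\qquad
\omega(x/\Theta)=\Theta^{-\alpha}\omega(x)\quad(0<x\le1).
\]
Then $\omega$ is nondecreasing and $\omega(x)/x^\beta$ is nonincreasing, so
$\omega$ is subadditive. On $(0,1]$ we have
$\max(x^\beta,c_*x^\alpha)\le\omega(x)\le x^\alpha$. The function $\omega$
is constant on each interval $[x_-,x_+]=[\Theta^{-j},\Lambda\Theta^{-j}]$,
$j\ge1$. We call these intervals \emph{plateaus}.

In Fermi coordinates along a geodesic, a $C^2$ metric of curvature $K$ reads
$A^2dt^2+dy^2$, with $A=1+O(y^2)$. A nearby geodesic $y=D(t)$, making an
angle $\vartheta$ with $\partial_t$, satisfies
\begin{equation}\label{fermi}
\dot D=A\tan\vartheta=\vartheta+O\bigl((|D|+|\vartheta|)^3\bigr),\qquad
\dot\vartheta=-\int_0^D KA\,dy .
\end{equation}
If the two geodesics are disjoint and $|K|\le1$, then $|\vartheta|\le C|D|$.
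Thus nearby leaves of a lamination are almost parallel. On a short normal to
a leaf, the distance to the lamination is almost the distance measured along
the normal.

\begin{proposition}\label{metric}
There are a metric $g=e^{2u}h$, with $u\in C^r$ and $0\le u\le C$, and a
$g$-geodesic lamination $\lambda$, whose leaves correspond bijectively to
those of $\lambda_h$ through their endpoints, such that
\[
K_g=-\kappa,\qquad\kappa:=\omega(\delta),\qquad\delta:=d_g(\cdot,\lambda).
\]
Moreover, the set $\{\delta<x\}$ has area at most $Cx^{1-\beta/2}$.
\end{proposition}

\begin{proof}
Let $0<\varsigma<1$. For every Lipschitz function $k:M\to[\varsigma,1]$, the
equation $\triangle_hu=ke^{2u}-1$ has a unique solution \cite{KW}. It
satisfies $0\le u\le\frac12\log(1/\varsigma)$, and $g_k=e^{2u}h$ has
curvature $-k$. Straightening $\lambda_h$ gives a $g_k$-geodesic lamination
that depends continuously on $k$. Let $\delta_k$ be the $g_k$-distance to
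it. The functions $\max(\varsigma,\omega(\delta_k))$ have a Lipschitz
constant independent of $k$. By Schauder's fixed point theorem, there is $k$
with $k=\max(\varsigma,\omega(\delta_k))$.

We estimate areas for this $k$. By the Gauss--Bonnet formula, the
complementary polygons carry all the curvature, so the lamination has zero
area. Let $\ell$ be a side of a polygon. Let $w(t)$ be the length of the
normal segment entering the polygon at $\ell(t)$, stopped at the next leaf
or at a small length $c$. Where $w=c$, the function $k$ is bounded below on
a definite part of this segment. Hence $\{w=c\}$ has bounded length, by
Gauss--Bonnet. For the same reason $\{\delta_k\ge c\}$ has bounded area.

Since the distance between geodesics is convex, $\{w<c\}$ has at most one
component for each other side. On such a component \eqref{fermi} gives
$\dot\vartheta\ge w^{1+\beta}/C$, so the time spent in $\{w>y\}$ is at most
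$Cy^{-\beta/2}$. Therefore $\int\min(w,x)\,dt\le Cx^{1-\beta/2}$. Summing
over the sides, we find that $\{\delta_k<x\}$ has area at most
$Cx^{1-\beta/2}$ and that the total area is at most $C$.

Since $\triangle_hu\ge-1$ and $\int e^{2u}\le C$, the mean value inequality
gives $u\le C$. Then $k$ is bounded in $C^\alpha$ and $u$ is bounded in
$C^r$. Let $\varsigma\to0$ along a sequence for which the metrics converge
in $C^2$ and the laminations converge in the Hausdorff topology. The
curvature formula and the area bound pass to the limit. By the Morse lemma,
the limit leaves have the endpoints of the leaves of $\lambda_h$. Two limit
leaves with the same endpoints would bound a flat strip. This strip would
lie in $\lambda$, which has zero area.
\end{proof}

\subsection{Gaps, returns and resonances}

For $0<x\le1$ set
\[
T(x)=\omega(x)^{-1/2},\qquad n(x)=1+\int_x^1T(y)\,\frac{dy}y .
\]
We call $n(x)$ the \emph{depth} of $x$, and we denote by $\sigma$ the
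inverse function of $n$. Direct integration gives, for $Z\ge1$,
\begin{equation}\label{depth}
T(x)\le Cn(x),\qquad\sigma(Zn)\le CZ^{-2/\beta}\sigma(n),\qquad
T(x)\asymp_*n(x)\asymp_*x^{-\alpha/2}.
\end{equation}
It also gives $n(x_+)\le CT(x_+)$ at the top of each plateau.

We use the linear recurrence of pseudo-Anosov laminations, in the following
form.

\smallskip\noindent
{\bf(R)} \emph{There is $A_0\ge4$, independent of $\Lambda$, with the
following property. Let $\ell$ be a leaf, $t\in\R$ and $m\ge C$. Consider
the times $t^*$ for which some deck transformation $\Gamma$ satisfies
$d(\Gamma\ell(t^*+s),\ell(t+s))\le A_0$ for all $|s|\le m$. Every interval
of length $Cm$ contains such a time, and $|t^*-t|\ge m/C$ whenever
$\Gamma\ne1$.}
\smallskip

This is standard; its symbolic version is in \cite{DHS}. Indeed, in the flat
metric of the pseudo-Anosov map, two leaves fellow travel when they run
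along a horizontal rectangle. A power of the map gives this rectangle unit
width. The two assertions then follow by compactness, from the minimality of
the two foliations. They transfer to $g$ by the Morse lemma, since $g$ and
$h$ are $C$-bi-Lipschitz.

We say that $t^*$ is an \emph{$n$-return} of $t$ along $\ell$ if, for some
deck transformation $\Gamma$, the point $\Gamma\ell(t^*)$ lies on the normal
to $\ell$ at $\ell(t)$, at distance at most $\sigma(n)$. A \emph{gap} is a
segment of a normal that avoids $\lambda$. In the next lemma, distances are
small and $n,m$ are large.

\begin{lemma}\label{geom}
The following properties hold.
\begin{enumerate}
\item[(a)] Two leaves at distance $D(t)$ satisfy $|\dot D|\le CD/T(D)$ and
$\dot\vartheta\asymp D/T(D)^2$. In particular $n(D(t))$ is $C$-Lipschitz.
\item[(b)] If $N\ge n$, the trace of $\lambda$ on a normal segment of length
$\sigma(n)$ is covered by $CN/n$ intervals of length $\sigma(N)$. Hence, in
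a normal segment of length $D$, the points within $x$ of $\lambda$ form a
proportion at most $C(x/D)^{1-\beta/2}$, and there is a gap of length $cD$.
\item[(c)] Two leaves that stay within $A_0$ of each other for a time $m$
are within $\sigma(m/C)$ at the middle of this time.
\item[(d)] The $n$-returns of $t$ are $n/C$-separated and $Cn$-dense. One of
them satisfies $0<|t^*-t|\le Cn$ and is at distance at least $\sigma(Cn)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Between two leaves we have $\kappa\le\omega(D)$, so
$\dot\vartheta\le CD\omega(D)$. If $|\vartheta|$ were much larger than
$D/T(D)$, the leaves would cross. This proves the upper bounds in (a). The
lower bound is clear when there is no leaf between the two.

A short maximal gap joins two sides of a polygon that stay close for a long
time. By the Morse lemma these sides are asymptotic. There are finitely many
such spikes modulo deck transformations. Along a spike, $D\to0$ and
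$\dot\vartheta\asymp D\omega(D)$, so $n(D)$ grows with speed $\asymp1$.
Thus a gap of length at least $\sigma(N)$ lies within $CN$ of a fixed base
point of its spike. Suppose that two gaps of a segment of length $\sigma(n)$
belong to translates of the same spike. Their sides fellow travel for a time
$n/C$, so by (R) their distances to the base point differ by at least $n/C$.
The segment therefore has at most $CN/n$ maximal gaps of length at least
$\sigma(N)$.

The lamination has zero area and Lipschitz holonomy, so it meets the segment
in a null set. By \eqref{depth}, the complement of the above gaps has length
at most
\[
\sum_{j\ge0}C2^j(N/n)\,\sigma(2^jN)\le C(N/n)\,\sigma(N).
\]
This proves (b), and (b) gives the lower bound in (a) for all pairs of
leaves.

In (c), the angle $\vartheta$ is monotone and bounded. By (b) it increases
at a definite rate as long as $D\ge c$. So $D<c$ except during a bounded
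time at each end. Start from the middle, in the direction in which $D$ does
not decrease. By (a), $D$ doubles within a time $CT(D)$, and afterwards its
depth decreases with speed at least $1/C$. Hence the depth at the middle is
at least $m/C$.

The separation in (d) follows from (a) and (R), and the density from (R) and
(c). A return with $0<|t^*-t|\le Cn$ cannot be an $N$-return with $N\gg n$,
again by separation.
\end{proof}

The next lemma is what prevents a displaced geodesic from landing on another
leaf. Given $w,\rho,Z$ and a leaf $\ell$, we call a time $t$ \emph{resonant}
if the normal at $\ell(t)$ contains two points of $\lambda$, both within
$\sigma(n(w)/Z)$ of $\ell(t)$, whose distance differs from $w$ by at most
$\rho w$.

\begin{lemma}\label{res}
For every $Z\ge1$ there is $\rho\in(0,1)$, independent of $\Lambda$, such
that the following holds for all small $w$. If $n'$ is large,
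$n'\le\rho T(w)$, and $I$ is an interval of length at least $T(w)/Z$, then
every time has at least $|I|/(Cn')$ non-resonant $n'$-returns in $I$.
\end{lemma}

The proof is given in Appendix \ref{appres}.

\subsection{Almost convex Jacobi fields}

Let $\gamma$ be a unit speed geodesic of a metric $g'$ close to $g$. Let $J$
solve
\[
\ddot J=VJ,\qquad V=-K_{g'}(\gamma).
\]
For an interval $I$, let $kI$ be its concentric dilate, and let $I^-,I^+$ be
the two adjacent intervals of the same length. We denote by $a(I)$ the mean
of $J$ on $I$, and we put
\[
\Delta(I)=a(I^-)-2a(I)+a(I^+)=|I|\int\ddot\chi_I\,J .
\]
Here $\chi_I$ is the quadratic B-spline supported on $3I$. It satisfies
$0\le\chi_I\le1$, and $\chi_I\ge1/2$ on $I$. Cut $3I$ into intervals $I'$ of
length $q=2^{-j}|I|$. Then
\begin{equation}\label{spline}
\chi_I=\sum_{3I'\subset3I}\pi_{I'}\chi_{I'},\qquad
\Delta(I)=\frac{|I|}q\sum_{3I'\subset3I}\pi_{I'}\Delta(I'),\qquad
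0<\pi_{I'}\le1.
\end{equation}
For $j=1$ the weights are $\frac14,\frac34,\frac34,\frac14$. In general the
$i$th interval from either end has weight at most $i^24^{-j}$.

We fix a small $\epsilon$ and set $\eta=\epsilon^3$. If $J>0$ in the
interior of $3I$ and $\Delta(I)<-\eta a(I)$, we call $I$ \emph{concave}.

\begin{proposition}\label{key}
If $\Lambda$ is large and then $\epsilon$ is small, there are $Q>0$ and a
neighborhood $\U$ of $g$ in $\mathcal G^r(M)$ with the following property.
Let $g'\in\U$ and $|I_0|\ge Q$. Assume that $g'$ has no conjugate points on
geodesic arcs of length $|I_0|$, and that $J>0$ in the interior of $3I_0$.
Assume also that $\Delta(I_0)\le4\eta a(I_0)$, and that no $I$ with
$3I\subset3I_0$ and $|I|\le|I_0|/2$ is concave. Then:
\begin{enumerate}
\item $I_0$ is not concave;
\item on some interval $I\subset I_0$ of length $m\ge\epsilon^4|I_0|/2$, the
geodesic $\gamma$ stays within distance $1$ of a leaf, and on a subset of
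$I$ of measure $m/2$ we have $\delta(\gamma)\le\sigma(m)$ and
$J\ge a(I_0)/C$.
\end{enumerate}
\end{proposition}

We call \emph{dyadic} the intervals obtained by repeatedly halving
$I_0^-,I_0,I_0^+$, and also their lengths. Let $m_*$ be the dyadic length in
$(\epsilon^4|I_0|/2,\epsilon^4|I_0|]$. The following elementary lemma is
proved in Appendix \ref{appquiet}.

\begin{lemma}\label{quiet}
Under the assumptions of Proposition \ref{key} on $J$, and for small
$\epsilon$, there is an interval $\Omega$ with $2I_0\subset\Omega\subset
3I_0$, at distance at least $c|I_0|$ from the ends of $3I_0$, such that:
\begin{enumerate}
\item[(i)] every dyadic $I$ with $|I|\le m_*$, within $10m_*$ of $\Omega$,
satisfies
\[
|\Delta(I)|\le C\eta a(I),\qquad|a(I^\pm)/a(I)-1|\le C\eta,
\]
and also $a(I)\asymp a(I_0)$ if $|I|=m_*$;
\item[(ii)] if $\Delta(I)\ge-\epsilon^{12}a(I)$ for every dyadic $I$ with
$|I|=m_*$ and $100I\subset\Omega$, then $I_0$ is not concave.
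\end{enumerate}
\end{lemma}

\subsection{Proof of Proposition \ref{key}}

Consider a sequence of data satisfying the assumptions, with $g'\to g$ in
$C^r$ and $|I_0|\to\infty$. It suffices to prove that the conclusions
eventually hold. We write $o(1)$ for quantities that tend to zero along the
sequence, uniformly in the intervals considered. We shall use a large
constant $H$ and a small constant $\nu$, both independent of $\Lambda$. The
order of choice is $H,\nu,\Lambda,\epsilon$.

When a leaf $\ell$ is $o(1)$-close to $\gamma$ on a long interval, the two
curves are almost parallel. We then parametrize $\ell$ so that $\ell(t)$ is
the $g$-nearest point to $\gamma(t)$; its speed is $1+o(1)$. We denote by
$W(t)$ the signed $g$-distance from $\ell$ to $\gamma(t)$, and we abbreviate
$\delta(\gamma(t))$ to $\delta(t)$.

Call a dyadic interval $I$ \emph{admissible} if $m=|I|\le m_*$ and
$100I\subset\Omega$. Let $m_0$ be a fixed large number. We will choose a
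dyadic length $m_1<m_*$ with $m_1\to\infty$. Let $e(m)$ be the sum of
$\sigma(m')$ over the dyadic $m'$ in $[m_1,\max(m,m_1)]$, so that
$e(m)\le C\sigma(m_1)=o(1)$. We prove the following for admissible $I$, by
induction on $m$.
\begin{enumerate}
\item[(A)] The mean of $|\log(J/a(I))|$ on $I$ is at most $\epsilon$.
\item[(B)] If $m\ge m_0$, there is a leaf $\ell_I$ for which $|W|\le e(m)$
on $3I$, and $|W|\le\sigma(H^2m)$ outside a subset of $3I$ of measure
$\epsilon m$.
\item[(C)] If $m>m_1$, then $\Delta(I)\ge-\epsilon^{12}a(I)$.
\end{enumerate}
For $m=m_*$, these statements and Lemma \ref{quiet} give the proposition.

\subsubsection*{The initial scales}
Since $J>0$ and $|V|\le2$, Riccati comparison gives $|\dot J|\le2J$ near
$\Omega$. Recenter at any sequence of times in $\Omega$, normalize $J$, and
pass to a limit. We obtain a $g$-geodesic with a positive Jacobi field on
$\R$. This field is convex, and by Lemma \ref{quiet}(i) its means on
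$[-L,L]$ grow at most like $L^{C\eta}$. So it is constant. Hence $\kappa=0$
along the limit geodesic, which is therefore a leaf. It follows that (A) and
(B) hold for $m\le m_1$, provided $m_1\to\infty$ slowly enough.

\subsubsection*{Step 1: consequences of the induction hypothesis}
Fix an admissible $I$ of length $m>m_1$, and normalize $a(I)=1$. Consider
the leaves $\ell_{I'}$ attached to the dyadic $I'\subset13I$ of length
$m/2$. Two consecutive ones are within $2\sigma(H^2m/2)$ at some time. By
Lemma \ref{geom}(a), for large $H$ they all stay within $\sigma(Hm)$ of one
leaf $\ell$ on $13I$. From now on $W$ refers to $\ell$. On $13I$ we have
$|W|\le e(m/2)+\sigma(Hm)$, and
\begin{equation}\label{top}
|W|\le2\sigma(Hm)\quad\text{outside a set of measure }C\epsilon m .
\end{equation}
Lemma \ref{geom}(c) compares $\ell$ with the leaves of smaller intervals.
Thus, on every interval of length $m'\in[4m_0,m]$ in $11I$,
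\begin{equation}\label{follow}
|W|\le\sigma(m'/C)\quad\text{outside a set of measure }C\epsilon m'.
\end{equation}

By (A) and the dyadic John--Nirenberg inequality \cite{JN}, every dyadic
$I'\subset13I$ with $|I'|\le m/2$ satisfies
\begin{equation}\label{JN}
\bigl|\{t\in I':|\log(J/a(I'))|>x\}\bigr|\le Ce^{-cx/\epsilon}|I'|\qquad
\forall x>0 .
\end{equation}
Let $\X$ be the union of those $I'$ for which $|a(I')-1|>\sqrt\epsilon$.
Outside $\X$ we have $|J-1|\le\sqrt\epsilon$. The maximal inequality,
applied to $(|J-1|-\sqrt\epsilon/2)_+$, and \eqref{JN} give
\begin{equation}\label{X}
\int_\X(J^4+J^{-4})\le Ce^{-c/\sqrt\epsilon}\,m .
\end{equation}

Put $p=7/(1-\alpha)$ and choose a plateau $[x_-,x_+]$ with
$T(x_+)\asymp_*\epsilon^pm$. Set
\[
\omega_0=\omega(x_+),\qquad\la x\ra=\min(\omega(|x|),\omega_0),\qquad
\sigma_1=\sigma(m/H).
\]

\subsubsection*{Step 2: two nearby arcs of $\gamma$}
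Let $s,s^*\in9I$ and let $\Gamma$ be a deck transformation. Suppose that
$\Gamma\ell(s^*)$ lies on the normal at $\ell(s)$, at distance at most
$\bar D$, where $\bar D=o(1)$ and $n(\bar D)\le cm$. Let $q$ be a dyadic
length comparable to a small constant times $T(\bar D)$. Assume that the
dyadic interval of length $q$ containing $s$ has mean $1+O(\sqrt\epsilon)$.

For $|t-s|\le6q$, let $\Gamma\ell(t^*)$ be the point on the normal at
$\ell(t)$, and let $D_0(t)$ be its signed distance. Then $dt^*/dt=1+o(1)$,
and $|D_0|\le2\bar D$ by Lemma \ref{geom}(a). Let $D(t)$ be the ordinate of
$\Gamma\gamma$ in the $g'$-Fermi coordinates along $\gamma$. All the curves
are almost parallel, so
\begin{equation}\label{DW}
D(t)=D_0(t)+W(t^*)-W(t)+o\bigl(|D_0(t)|+|W(t)|+|W(t^*)|\bigr).
\end{equation}
Write the second equation of \eqref{fermi} as $\dot\vartheta=(V+b)D$. Since
$K_{g'}-K_g$ tends to zero in $C^\alpha$,
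\begin{equation}\label{b}
b=\bar\kappa-\kappa(\gamma)+o(\omega(|D|)),\qquad|b|\le2\omega(|D|),
\end{equation}
where $\bar\kappa$ is the mean of $\kappa$ on the normal segment from
$\gamma(t)$ to $\Gamma\gamma$. This is the only use of the $C^r$ topology.

Set $E=D/J$ and $Y=J\vartheta-\dot JD$. By \eqref{JN}, the means of
$J^{\pm4}$ on our interval are bounded. As $|\dot J|\le2J$, this gives
$J^{\pm1}\le Cq^{1/4}$. Also $\bar D\le q^{-2}$. So, as long as
$|D|+|\vartheta|\le C\bar Dq^{1/4}$, equation \eqref{fermi} gives
\begin{equation}\label{EY}
\dot E=Y/J^2+O(\bar Dq^{-3}),\qquad\dot Y=bJ^2E+O(\bar Dq^{-3}).
\end{equation}
We claim that, for $|t-s|\le5q$,
\begin{equation}\label{apriori}
|E|\le C\bar D,\qquad|Y|\le C\bar D/q .
\end{equation}

Apply \eqref{follow} with $m'=Cn(\bar D)\le C_*q$, and use \eqref{JN}. In
each of the two end intervals of length $q$, we find a time $t_\pm$ at which
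$J\ge1/2$ and $|W(t_\pm)|,|W(t_\pm^*)|\le\bar D$. At these times
$|E|\le9\bar D$. Start two $g'$-geodesics at time $t_-$ with
$E=\pm12\bar D$ and $Y=0$. They also obey \eqref{b} and \eqref{EY}. As long
as $|E|\le13\bar D$, we have $|b|\le C\omega(\bar D)(1+J)$. Hence $E$ varies
along them by at most $C\bar Dq^2/T(\bar D)^2<\bar D$.

Two close geodesic arcs with the same endpoints coincide. Indeed, the thin
homotopy between them lifts by the exponential map, which is nonsingular up
to radius $|I_0|$. Thus $\Gamma\gamma$ stays between our two geodesics, and
$|E|\le13\bar D$. Interpolation in \eqref{fermi} bounds $\vartheta$, so
\eqref{EY} applies to $\Gamma\gamma$. It shows that $Y$ varies by at most
$C\bar D/q$. Since $E$ is bounded by $13\bar D$ and $\int J^{-2}\ge cq$, the
bound on $Y$ follows. This proves \eqref{apriori}.

From \eqref{EY}, \eqref{apriori} and Lemma \ref{geom}(a) we obtain
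\begin{equation}\label{slow}
|E(t_1)-E(t_2)|+|D_0(t_1)-D_0(t_2)|\le C\bar D\,(|t_1-t_2|/q)^{1/2}.
\end{equation}
Suppose that $J(t_i)=1+O(\sqrt\epsilon)$ for $i=1,2$, and that
$|t_1-t_2|\le\sqrt\epsilon\,q$. Then \eqref{DW} and \eqref{slow} give
\begin{equation}\label{hop}
W(t_2^*)-W(t_1^*)=W(t_2)-W(t_1)+O(\epsilon^{1/4}\bar D)
+o\bigl(|W(t_1)|+|W(t_2)|\bigr).
\end{equation}
In words, a quick change of $W$ is repeated at every return.

\subsubsection*{Step 3: displacement forces distance from $\lambda$}
Let $I_1$ be one of $I^-,I,I^+$. We claim that
\begin{equation}\label{dist}
\int_{(7I\setminus\X)\cap\{|W|>\sigma_1\}}\la W\ra\ \le\
C\int_{I_1}\la\delta\ra .
\end{equation}

Choose $Z$, independent of $\Lambda$, such that $2w\le\sigma(n(w)/Z)$ for
all small $w$. Let $\rho$ be given by Lemma \ref{res}. Let $S_j$ be the set
of $t\in7I\setminus\X$ with $|W(t)|>\sigma_1$ and
$2^j\le|W(t)|<2^{j+1}$. Put $n'=\rho T(2^{j+1})$.

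Take $t\in S_j$, set $w=|W(t)|$, and let $t^*\in I_1$ be an $n'$-return of
$t$. Step 2 applies with $\bar D=\sigma(n')\le C_*w$. If $H$ is large, we
can use \eqref{follow} at a scale $m'\le C_*q$ for which
$\sigma(m'/C)\le\rho w/100$. Together with \eqref{JN}, this gives a time
$t_1$ within $\sqrt\epsilon\,q$ of $t$ such that
\[
J(t_1)=1+O(\sqrt\epsilon),\qquad|W(t_1)|,\ |W(t_1^*)|\le\rho w/100 .
\]
By \eqref{hop}, $|W(t^*)-W(t)|\le\rho w/10$. If $\delta(t^*)<\rho w/2$, then
$\ell$ and the leaf nearest to $\gamma(t^*)$ make $t^*$ resonant. Hence, by
Lemma \ref{res}, $t$ has at least $m/(Cn')$ returns in the set
\[
S_j^*=\bigl\{t^*\in I_1:\ 2^{j-1}\le|W(t^*)|\le2^{j+2},\
\delta(t^*)\ge\rho2^{j-1}\bigr\}.
\]
By Lemma \ref{geom}(d), each $t^*$ is an $n'$-return of at most $Cm/n'$
times in $7I$. Double counting gives $|S_j|\le C|S_j^*|$. The sets $S_j^*$
have bounded overlap, and $\la2^{j+1}\ra\le(4/\rho)\la\delta\ra$ on $S_j^*$.
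Summing over $j$ proves \eqref{dist}.

\subsubsection*{Step 4: reference pairs and proof of {\rm(A)}}
Let $n_0=n(\nu^2x_+)$, and let $q$ be the length that Step 2 attaches to
$T(x_+)$. For each dyadic $I'\subset5I$ of length $q$, choose an
$n_0$-return of its center as in the last assertion of Lemma \ref{geom}(d).
We have
\[
n_0\le(C+2|\log\nu|)\,T(x_+),\qquad
n(2\nu^{-2}x_-)\ge\log(\nu^2\Lambda/2)\,T(x_+).
\]
So, if $\Lambda$ is large in terms of $\nu$,
\begin{equation}\label{plateau}
\nu^{-2}x_-\le|D_0|\le2\nu^2x_+\qquad\text{on }3I'.
\end{equation}
By symmetry we treat the case $D_0>0$. By Lemma \ref{quiet}(i), all dyadic
intervals in $13I$ of length between $\epsilon^{p+5}m$ and $m$ have mean
$1+O(\epsilon^2)$. We apply Step 2 with $\bar D$ equal to the value of $D_0$
at the center, so that $D_0\asymp\bar D$ and $q^{-2}\asymp\omega_0$. By Lemma
\ref{geom}(d), as $I'$ and $t\in3I'$ vary, each time occurs as $t^*$ at most
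$C$ times.

Set
\[
R=D/D_0,\qquad\mu(t)=\bigl(|W(t)|+|W(t^*)|\bigr)/D_0(t).
\]
By \eqref{DW}, $|R-1|\le2\mu+o(1)$. By \eqref{follow} at a scale $C_*q$, we
have $\mu\le\nu/20$ outside a subset of $3I'$ of measure $C_*\epsilon q$.
Now $E/D_0=R/J$ is slowly varying by \eqref{slow}. Together with \eqref{JN},
this shows that $f:=D_0/E=J/R$ satisfies $|f-1|\le\nu$ on all of $3I'$. In
particular $R\asymp J$, and
\begin{equation}\label{R}
|R-1|\le2\min(\nu,\mu)+o(1)\qquad\text{outside }\X .
\end{equation}

Let $G$ be the set of $t\in I$ with $|W(t)|,|W(t^*)|\le\sigma_1$, where we
use the pair attached to the interval $I'$ containing $t$. By \eqref{top},
$|I\setminus G|\le C\epsilon m$. On $G$ we have $|R-1|\le\epsilon^2$.
Consider a dyadic $I''\subset I$ of length $\asymp\epsilon^4q$, and let
$\phi$ be the proportion of $I''$ outside $G$. By \eqref{slow}, the function
$X=\log(J/a(I''))$ is constant up to $C\epsilon^2$ on $I''\cap G$. By
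\eqref{JN}, its quadratic mean is $O(\epsilon)$, and its mean is
$O(\epsilon^2)$ because $e^X$ has mean one. By the Cauchy--Schwarz
inequality, the mean of $|X|$ is then at most
$C\epsilon^2+C\epsilon\sqrt\phi$. Averaging over $I''$, we find that the
mean of $|\log J|$ on $I$ is at most $C\epsilon^{3/2}$. This proves (A).

\subsubsection*{Step 5: convexity and proof of {\rm(C)}}
Fix a reference pair. Let $b_0$ be the mean of $\kappa$ on the normal
segment from $\ell$ to $\Gamma\ell$. Let $\vartheta_0$ be the angle of
$\Gamma\ell$ in Fermi coordinates along $\ell$, and put
$u_0=\vartheta_0/D_0$. By \eqref{fermi},
\[
\dot D_0/D_0=u_0+o(q^{-1}),\qquad\dot u_0=b_0-u_0^2+o(q^{-2}).
\]
Put $v=Y/(Ef^2)$ and $P=f(u_0-v)$. Both $u_0$ and $v$ are $O(1/q)$. From
\eqref{EY} we compute
\[
\dot E/E=vR^{-2}+o(q^{-1}),\qquad
\dot v=bR^2+v^2R^{-2}-2u_0v+o(q^{-2}),
\]
and therefore
\begin{align*}
\dot f&=P+fv(1-R^{-2})+o(q^{-1}),\\
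\dot P&=f\bigl(b_0-bR^2+u_0v(1-R^{-2})\bigr)+o(q^{-2}).
\end{align*}
Recall that $J=fR$ and $|b|\le C\omega_0(1+R)$. Two integrations by parts
give
\begin{equation}\label{weak}
\int\ddot\chi_{I'}J\ \ge\ \int\chi_{I'}f\,(b_0-b)
-C\omega_0\int_{3I'}|R-1|(R^2+R^{-2})-o(\omega_0q).
\end{equation}

We claim that, outside $\X$,
\begin{equation}\label{gain}
b_0-b\ \ge\ \la\delta\ra-C\omega_0\min(\nu,\mu)-o(\omega_0).
\end{equation}
Suppose first that $\mu\le\nu$. The segments defining $\bar\kappa$ and $b_0$
lie within $o(D_0)$ of a common geodesic. Their endpoints differ by at most
$(\mu+o(1))D_0$, and $\kappa\le\omega_0$ on both. So
$|\bar\kappa-b_0|\le C\mu\omega_0+o(\omega_0)$, and \eqref{gain} follows
from \eqref{b}.

Suppose now that $\mu>\nu$. This is where the plateau is needed. By
\eqref{plateau} and Lemma \ref{geom}(b), the segment defining $b_0$ has
$\delta\ge x_-$ except on a proportion $C\nu$. Hence
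$b_0\ge(1-C\nu)\omega_0$. On the other hand,
\[
\bar\kappa-\kappa(\gamma)\le\omega(\delta+2D)-\omega(\delta),\qquad
D\le4\nu^2x_+ .
\]
If $\delta+2D\le x_+$, the difference on the right is at most
$\omega_0-\la\delta\ra$. Otherwise $\delta\ge x_+/2$, so that
$\la\delta\ra=\omega_0$, and the difference is at most
$2D\omega(\delta)/\delta\le C\nu^2\omega_0$. In both cases \eqref{gain}
follows.

Since $\omega(x)/x^\beta$ is nonincreasing and $\omega(D_0)=\omega_0$, we
have for every $x$
\[
\omega_0\min(\nu,|x|/D_0)\le\frac{\omega_0\sigma_1}{D_0}
+\nu^{1-\beta}\la x\ra\,{\bf1}_{\{|x|>\sigma_1\}} .
\]
By \eqref{depth} and the choice of $p$,
\[
\omega_0\sigma_1/D_0\le C_*\epsilon^{2p(1/\alpha-1)}m^{-2}
\le C_*\epsilon^{14}m^{-2}.
\]
Insert \eqref{R} and \eqref{gain} in \eqref{weak}, and sum over $I'$ with
the weights \eqref{spline} of $\chi_{I_1}$. The contribution of $\X$ is
negligible by \eqref{X}. We get
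\[
\int\ddot\chi_{I_1}J\ \ge\ \frac14\int_{I_1}\la\delta\ra
-C\nu^{1-\beta}\int_{(7I\setminus\X)\cap\{|W|>\sigma_1\}}\la W\ra
-\frac{\epsilon^{13}}m .
\]
The constants $C$ here and in \eqref{dist} do not depend on $\nu$ or
$\Lambda$. Choosing $\nu$ small, we conclude that
\begin{equation}\label{convex}
\Delta(I_1)\ \ge\ \frac m8\int_{I_1}\la\delta\ra-\epsilon^{13}.
\end{equation}
This proves (C).

\subsubsection*{Step 6: proof of {\rm(B)}}
By \eqref{convex} and Lemma \ref{quiet}(i),
$\int_{3I}\la\delta\ra\le C\eta/m$. Put $w_0=\sigma(H^3m)$. Apply Lemma
\ref{res} with $Z=CH^4$, which gives a number $\rho'$, and put
$n'=\rho'T(2\sigma_1)\asymp_*m$. Let $F$ be the set of
$t\in3I\setminus\X$ such that
\[
|W(t)|\le\sigma_1,\qquad\delta(t)\le\rho'w_0/10 .
\]
Where one of these inequalities fails, $\la W\ra$ or $\la\delta\ra$ is at
least $c_*m^{-2}$. So \eqref{dist} and \eqref{X} give
$|3I\setminus F|\le C_*\eta m$. Let $F'$ be the set of $t\in F$ all of whose
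$n'/2$-returns in $3I$ belong to $F$. Each time has at most $C_*$ such
returns, so
\[
|3I\setminus F'|\le C_*\eta m<\epsilon^2m .
\]
For $t\in F$, let $\ell_t$ be a leaf nearest to $\gamma(t)$.

Let $t_1,t_2\in F'$ with $|t_1-t_2|\le\epsilon^2m$. We claim that
$w:=|W(t_1)-W(t_2)|$ is less than $w_0$. Otherwise $w_0\le w\le2\sigma_1$,
and Lemma \ref{res} gives an $n'$-return $t_1^*\in I$ of $t_1$ that is not
resonant for $w$. The corresponding time $t_2^*$ is an $n'/2$-return of
$t_2$, so $t_1^*,t_2^*\in F$. By \eqref{hop},
\[
\bigl|\,|W(t_1^*)-W(t_2^*)|-w\,\bigr|\le\rho'w/10 .
\]
By Lemma \ref{geom}(a), the distance from $\ell_{t_2^*}$ to $\ell$ changes
by at most $C_*\epsilon^2w$ between $t_1^*$ and $t_2^*$. The leaves
$\ell_{t_1^*}$ and $\ell_{t_2^*}$ therefore make $t_1^*$ resonant. This
contradiction proves the claim.

Consequently $\ell_{t_1}$ and $\ell_{t_2}$ are within $2w_0$ at time $t_1$,
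and so within $\sigma(H^3m/C)$ throughout $3I$. Any two times of $F'$ are
joined by a chain in $F'$ with steps at most $\epsilon^2m$. Hence, at each
time of $3I$, no gap longer than $\sigma(H^3m/C)$ separates two of the
leaves $\ell_t$, $t\in F'$. By Lemma \ref{geom}(b), these leaves are all
within $C\sigma(H^3m/C)\le\frac12\sigma(H^2m)$ of each other.

By \eqref{top}, there is $t_0\in F'$ with $|W(t_0)|\le2\sigma(Hm)$. Take
$\ell_I=\ell_{t_0}$. At the times of $F'$, the geodesic $\gamma$ is within
$\sigma(H^2m)$ of $\ell_I$. Moreover $\ell_I$ stays within $\sigma(Hm/C)$ of
$\ell$ on $3I$. So $\gamma$ stays within
$e(m/2)+\sigma(Hm)+\sigma(Hm/C)\le e(m)$ of $\ell_I$ on $3I$. This proves
(B), and completes the proof of Proposition \ref{key}. \qed

\section{Proof of Theorem \ref{main}}\label{pfmain}

Let $g$ and $\U$ be given by Propositions \ref{metric} and \ref{key}. Along
a leaf of $\lambda$ the curvature vanishes, so there is a parallel normal
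Jacobi field. It defines a nonzero vector in the contact plane whose orbit
under the linearized flow is bounded. Hence the geodesic flow of $g$ is not
Anosov.

If $I$ is concave, then $a(3I)\le a(I)$. Since
$V\ge-\|K_{g'}-K_g\|_\infty$, we get
\[
-\eta a(I)>\Delta(I)=|I|\int\chi_IVJ
\ge-3\|K_{g'}-K_g\|_\infty|I|^2a(I).
\]
Shrinking $\U$, we may thus assume that every concave interval has length at
least $Q$.

\begin{lemma}\label{noconcave}
Let $g'\in\U$, and let $J$ be positive in the interior of a compact interval
$\bar I$. If $g'$ has no conjugate points on geodesic arcs of length
$|\bar I|/3$, then no $I$ with $3I\subset\bar I$ is concave.
\end{lemma}

\begin{proof}
Otherwise, choose such a concave interval $I_0$ whose length is less than
twice the infimum of the possible lengths. It satisfies the assumptions of
Proposition \ref{key}, and contradicts its first conclusion.
\end{proof}

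Suppose that some $g'\in\U$ has conjugate points. Take a shortest geodesic
arc with conjugate endpoints, parametrized by an interval $3I_0$. Let $J$ be
a Jacobi field that is positive inside and vanishes at both ends. By Lemma
\ref{noconcave}, no interval is concave. In particular, up to reversing
time, $a(I_0^-)\ge\frac9{10}a(I_0)$.

Let $x_j,y_j$ be the means of $J$ on the first two dyadic intervals of
length $2^{-j}|I_0|$, counted from the left end. Assume that
$x_j\ge\frac9{10}y_j$, which holds for $j=0$. Let $z_1,\dots,z_4$ be the
first four means at the next level, and put $d_i=z_i-z_{i+1}$. The absence
of concave intervals gives $d_{i+1}\le d_i+\eta z_{i+1}$, so
\[
-x_j/9\le x_j-y_j=\tfrac12(d_1+2d_2+d_3)\le2d_1+C\eta x_j .
\]
Thus $d_1\ge-x_j/15$. As $z_1=x_j+d_1/2$ and $z_2=x_j-d_1/2$, we obtain
\[
x_{j+1}\ge\tfrac{29}{30}x_j,\qquad x_{j+1}\ge\tfrac9{10}y_{j+1}.
\]
By induction $x_j\ge(29/30)^jx_0$. But $J$ vanishes at the left end, so
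$x_j=O(2^{-j})$. This contradiction proves Theorem \ref{main}. \qed

\section{Proofs of Theorems \ref{hyp} and \ref{stab}}\label{pfapp}

By Theorem \ref{main} and Lemma \ref{noconcave}, no metric in $\U$ has
conjugate points or concave intervals. The second conclusion of Proposition
\ref{key} therefore applies to every positive Jacobi field and every long
interval $I_0$ with $\Delta(I_0)\le4\eta a(I_0)$.

\subsection{Absence of strips}

\begin{lemma}\label{strip}
Let $g'\in\U$. Two $g'$-geodesics of the universal cover that stay at
bounded distance from each other coincide.
\end{lemma}

\begin{proof}
Suppose that $\gamma_0\ne\gamma_1$ stay at bounded distance. They are
disjoint, because on a surface without conjugate points geodesic rays from a
point diverge \cite{Green}. In this proof, $c',C'$ may depend on
$\gamma_0,\gamma_1,\Lambda$ and $\epsilon$.

Fix a geodesic segment $S$ joining $\gamma_0$ to $\gamma_1$. Take two more
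such segments, of bounded length, very far away on either side of $S$. Join
their corresponding points by geodesics $\gamma_\theta$, $0\le\theta\le1$,
parametrized so that $\gamma_\theta(0)\in S$. These geodesics are minimizing
and pairwise disjoint, and they fill the region between the two far
segments. The normal component $J_\theta$ of $\partial_\theta\gamma_\theta$
is a positive Jacobi field, and the area element is
$J_\theta\,dt\,d\theta$.

Let $a_\theta(L)$ and $\Delta_\theta(L)$ be the quantities $a,\Delta$ of
$J_\theta$ on $[-L/2,L/2]$, and put
$\mathcal A(L)=\int_0^1a_\theta(L)\,d\theta$. Then $L\mathcal A(L)$ is the
area swept during this time. For large $L$, the swept region contains a
fixed piece of the strip near $S$ and is covered by $C'L$ unit balls. Hence
\[
c'/L\le\mathcal A(L)\le C',\qquad
\mathcal A(3L)=\mathcal A(L)+\tfrac13\int_0^1\Delta_\theta(L)\,d\theta .
\]
The function $\mathcal A$ cannot grow by a factor $1+\eta/3$ at too many
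consecutive triadic scales. Taking the two segments far enough, we thus find
arbitrarily large $L$ with
$\int\Delta_\theta(L)\,d\theta\le\eta\mathcal A(L)$.

Since $\Delta_\theta\ge-\eta a_\theta$, the parameters $\theta$ for which
$\Delta_\theta(L)\le4\eta a_\theta(L)$ contribute at least half of
$\mathcal A(L)$. Apply Proposition \ref{key}(2) to each of them. The part of
the swept region where $\delta\le\sigma(\epsilon^4L/2)$ then has area at
least $c\epsilon^4L\mathcal A(L)\ge c'$. By Proposition \ref{metric} and
\eqref{depth}, this area is at most $C'L^{1-(2-\beta)/\alpha}$. Since
$2-\beta>\alpha$, this tends to zero as $L\to\infty$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{stab}}

Let $g'\in\U$. Two orbits that stay close after reparametrization lift to
geodesics at bounded distance, which coincide by Lemma \ref{strip}. So the
geodesic flow of $g'$ is expansive.

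All $g'$-geodesics of the universal cover are minimizing. By Morse's theorem
\cite{Morse}, each has two distinct endpoints on the circle at infinity, and
any two distinct points of this circle are the endpoints of a geodesic. By
Lemma \ref{strip} this geodesic is unique. Uniqueness and compactness imply
that it depends continuously on its endpoints. They also imply that, as
$g'\to g$, it converges to the corresponding $g$-geodesic in the $C^1$
sense, uniformly over all geodesics.

After shrinking $\U$, the nearest point projection is therefore a
homeomorphism from each $g'$-geodesic to the corresponding $g$-geodesic.
These projections are equivariant and vary continuously. They induce an
orbit equivalence, which tends to the identity as $g'\to g$. \qed

\subsection{Proof of Theorem \ref{hyp}}

Let $\gamma$ be a closed geodesic of $g'\in\U$, of period $\tau$. As there
are no conjugate points, the normal Jacobi fields equal to $1$ at time $0$
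and to $0$ at time $L$ converge, as $L\to\infty$, to a positive field $J$.
The ratio $J(t+\tau)/J(t)$ is constant, and it is an eigenvalue of the
linearized Poincar\'e map. If $\gamma$ is not hyperbolic, then $J$ is
periodic. Hence $\Delta(I_0)=0$ whenever $|I_0|$ is a multiple of $\tau$. By
Proposition \ref{key}(2), a lift of $\gamma$ stays within distance $1$ of a
leaf during arbitrarily long times. The deck transformation preserving this
lift then contradicts (R). So all closed geodesics of $g'$ are hyperbolic.

The pairs of fixed points of deck transformations are dense among pairs of
points at infinity. Since geodesics depend continuously on their endpoints,
the periodic orbits of $g$ are dense in the unit tangent bundle. By Theorem
\ref{main}, this is not a hyperbolic set. \qed

\appendix

\section{Proof of Lemma \ref{res}}\label{appres}

Constants with a subscript $Z$ may depend on $Z$, but not on $\Lambda$.
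Measure time in units of $T(w)$ and distance in units of $w$. For small $w$,
the cubic errors in \eqref{fermi} are negligible, and we identify slopes
with angles. It suffices to treat an interval $I$ of length $\asymp c_Z$,
with $c_Z$ small.

By Lemma \ref{geom}(a), every leaf involved in a resonance during $I$
crosses the central normal within $\sigma(n(w)/2Z)$ of $\ell$, in the
original units. Let $0<\xi\le1$. By Lemma \ref{geom}(a),(b) and
\eqref{depth}, there is a family of at most $C_Z\xi^{-\beta/2}$ leaves such
that each of the leaves involved stays $C\xi$-close on $I$ to one of the
family, in position and in slope. We call this family a $\xi$-net. Moreover,
the distance $D$ between two leaves is convex, with $\ddot D\asymp1$ when
$D\asymp1$.

Put $\xi=\rho^{(1-\beta)/2}$. Consider first the resonances at which the two
leaves have relative slope at least $\xi$. Replace both leaves by members of
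a $\rho$-net. For each of the $C_Z\rho^{-\beta}$ resulting pairs, the times
with $|D-1|\le C\rho$ and $|\dot D|\ge\xi/2$ lie in two intervals of length
$C\rho/\xi$.

For the other resonances, replace the lower leaf by a member $\ell_1$ of a
$\xi$-net. At a resonant time, some leaf above $\ell_1$ then satisfies
$|D-1|\le C\xi$ and $|\dot D|\le C\xi$. Let $t<t'$ be two such times for the
same $\ell_1$, with upper leaves $\ell'$ and $\ell''$, and put $d=t'-t$. At
time $t'$, the leaf $\ell'$ has height $1+O(\xi+d^2)$ and slope at least
$cd-C\xi$. The leaf $\ell''$ has height $1+O(\xi)$ and slope $O(\xi)$. Lemma
\ref{geom}(a), applied to $\ell'$ and $\ell''$, gives $cd\le C(\xi+d^2)$. As
$d$ is small, $d\le C\xi$.

The resonant times are therefore covered by at most $C_Z\rho^{-\beta}$
intervals, of total length at most
\[
C_Z\bigl(\rho^{1-\beta}/\xi+\xi^{1-\beta/2}\bigr).
\]
In our units $n'\le\rho$. By Lemma \ref{geom}(d), $I$ contains at least
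$|I|/(Cn')$ returns. The proportion of resonant ones is at most
$C_Z(\rho^{1-\beta}/\xi+\xi^{1-\beta/2}+\rho^{1-\beta})$. This is less than
$1/2$ for small $\rho$. \qed

\section{Proof of Lemma \ref{quiet}}\label{appquiet}

Normalize $a(I_0)=1$. Let $N$ be a large universal power of $2$. Cut $3I_0$
into $3N$ dyadic cells $I_i$, with means $a_i$. Since $a(3I_0)\le2$, we have
$a_i\le6N$. In \eqref{spline} the left side is at most $4\eta$, all weights
are positive, and $\Delta(I_i)\ge-\eta a_i$. Hence
$|\Delta(I_i)|\le C_N\eta$. So $(a_i)$ is within $C_N\eta$ of an affine
sequence. Because $a_i>0$, for small $\eta$ this implies that $a_i\le3$ for
all $i$. It also implies that, at distance at least $100$ cells from the
ends, $a_i\ge c/N$ and adjacent means have ratio within $1/50$ of $1$.

We now pass to finer levels, discarding at most two intervals at each end at
each step. At level $j$, let $c_j$ and $r_j$ be the maxima of
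$|\Delta(I)|/a(I)$ and $|a(I^\pm)/a(I)-1|$ over the remaining intervals. At
the initial level $j=0$ we have $c_0\le C_N\eta$ and $r_0\le1/50$.

Let $I'$ be a half of $I$. In \eqref{spline}, $\Delta(I')$ has coefficient
$3/2$, and the three other terms add up to at least $-C\eta a(I)$. Thus
\[
|\Delta(I')|\le\bigl(\tfrac23c_j+C\eta\bigr)a(I).
\]
Let $d_1,d_2,d_3$ be the differences between consecutive means on the four
halves of $I$ and $I^+$. Then
\[
a(I^+)-a(I)=\tfrac12(d_1+2d_2+d_3),
\]
and $d_2-d_1$, $d_3-d_2$ are values of $\Delta$ at level $j+1$. So
$|d_i|\le(\frac12r_j+Cc_j+C\eta)a(I)$. In particular the means on the two
halves of $I$ are within $2\%$ of $a(I)$, and
\[
c_{j+1}\le0.7\,c_j+C\eta,\qquad r_{j+1}\le0.55\,r_j+C(c_j+\eta).
\]
By induction, $c_j\le C_N\eta$ and $r_j\le C_N\eta+0.55^j/50$. As
$0.55<2^{-3/4}$, we get $r_j\le C_N\eta$ at all lengths at most $m_*$. The
sum of the $r_j$ over the larger lengths is bounded. This proves (i), with
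$\Omega$ the union of the cells at distance at least $105$ cells from the
ends.

For (ii), apply \eqref{spline} to $I_0$ and the cells $I_i$. The $110$ cells
nearest to each end have weights at most $C/N^2$ and satisfy
$\Delta(I_i)\ge-3\eta$. Their contribution is at least $-C\eta/N$, which is
at least $-\eta/2$ if $N$ is large. For every other cell, \eqref{spline} at
the length $m_*$ and the hypothesis give
\[
\Delta(I_i)\ge-C(|I_i|/m_*)^2\epsilon^{12}\ge-C\epsilon^4 .
\]
Hence $\Delta(I_0)\ge-\eta/2-C_N\epsilon^4\ge-\eta$. \qed

\end{document}
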